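\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gap}{{\rm gap}}
\newcommand{\var}{{\rm Var}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\eqdef}{\coloneqq}

\title[Two particles suffice for block shuffles]{Aldous' spectral gap phenomenon for block shuffles:\\ two particles suffice}
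\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a block shuffle, $n$ labeled particles occupy the vertices of a weighted hypergraph, and each hyperedge permutes its particles uniformly at random, at a rate given by its weight. Caputo conjectured that the spectral gap of this process is that of a single particle. We prove that, once $n$ exceeds an absolute constant, the spectral gap is exactly that of two indistinguishable particles. No assumption is made on the weights or on the sizes of the hyperedges.

More precisely, the inequality predicted by Caputo holds in every nontrivial irreducible representation of the symmetric group, with the only possible exception of $(n-2,2)$. For large $n$, this reduces the conjecture to one representation, which we do not settle.

The proof views eigenfunctions as multilinear forms. For a bounded number of particles, we compare the shuffle with the averaging process along each sequence of updates, and stop the comparison with a one-particle supermartingale. For many particles, we use a maximum principle over product states.
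\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, models and main results}\label{sec:intro}

Place $n$ labeled particles on the vertices of a weighted hypergraph, one per vertex, and let every hyperedge shuffle its particles at a rate equal to its weight. The resulting Markov chain on the symmetric group is the \emph{block shuffle}. On a graph it is the interchange process. In that case Caputo, Liggett and Richthammer \cite{CLR} proved Aldous' conjecture: the chain with $n!$ states has the same spectral gap as the random walk of one particle.

Caputo conjectured that this remains true on every weighted hypergraph; see \cite{Cesi,BC,AKP}. Bristiel and Caputo \cite{BC} proved it when the weight of a hyperedge depends only on its size. Alon, Kozma and Puder \cite{AKP} extended the octopus inequality of \cite{CLR} and treated several other families: hyperedges that add at most two vertices to a fixed set, certain trees of hyperedges, and hyperedges with at least $n-1$ vertices. Alon and Puder \cite{AP} placed the problem inside a conjecture on the unitary group, where two particles are expected to replace one.

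Caputo, Quattropani and Sau \cite{CQS} recently proved such a two-particle identity, on arbitrary hypergraphs, for the Kipnis--Marchioro--Presutti model and for general stochastic exchange models. As they point out, their theorem gives no information on the interchange process, and they list Caputo's conjecture among the main open problems in the area. Here we prove the two-particle identity for block shuffles, on all weighted hypergraphs with sufficiently many vertices.

\subsection{Block shuffles: a two-particle spectral gap identity}

\subsubsection{Setting and first main result}
Let $[n]\eqdef\{1,\ldots,n\}$ and fix nonnegative weights $w=(w_B)_{B\subseteq[n]}$. Write $\fS_B$ for the subgroup of $\fS_n$ that fixes every site outside $B$. The generator of the block shuffle is the group algebra element
\begin{equation}\label{eq:gen}
\cL\eqdef-\sum_{B\subseteq[n]}w_BQ_B,\qquad Q_B\eqdef I-P_B,\qquad P_B\eqdef\frac1{|B|!}\sum_{\sigma\in\fS_B}\sigma,
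\end{equation}
acting on functions on $\fS_n$. Its spectral gap $\gap(\cL)$ is the second smallest eigenvalue of $-\cL$, counted with multiplicity.

The same element acts on functions of $k$-subsets of $[n]$. There it generates the exclusion process with $k$ indistinguishable particles, and we denote it by $L_k^\sym$. For $k=1$ this is the random walk that jumps from $x$ to $y$ at rate $\sum_{B\ni x,y}w_B/|B|$. We write $\gamma$ for the spectral gap of this walk. Caputo's conjecture states that $\gap(\cL)=\gamma$.

\begin{theorem}[Two particles suffice]\label{th:main}
There is an absolute constant $n_0$ such that, for all $n\ge n_0$ and all nonnegative weights $w$,
\[
\gap(\cL)=\gap(L_2^\sym).
\]
\end{theorem}

Thus the gap of the chain with $n!$ states is an eigenvalue of an explicit matrix of order $\binom n2$.

\subsubsection{Representations and second main result}
For a partition $\mu$ of $n$, let $V_\mu$ be the corresponding irreducible representation of $\fS_n$, and let $\lambda(\mu)$ be the smallest eigenvalue of $-\cL$ on $V_\mu$. Then $\gamma=\lambda(n-1,1)$ and, for $n\ge4$,
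\begin{equation}\label{eq:gaps}
\gap(\cL)=\min_{\mu\ne(n)}\lambda(\mu),\qquad \gap(L_2^\sym)=\min\{\gamma,\lambda(n-2,2)\}.
\end{equation}
Caputo's conjecture therefore asks for $\lambda(\mu)\ge\gamma$ for every $\mu\neq(n)$. We prove all of these inequalities but one.

\begin{theorem}[All representations but one]\label{th:reps}
For all $n\ge n_0$, all nonnegative weights $w$, and all partitions $\mu$ of $n$ other than $(n)$ and $(n-2,2)$,
\[
\lambda(\mu)\ge\gamma .
\]
\end{theorem}

\begin{remark}
For $2\le k\le n-2$, the space of functions of $k$-subsets contains $V_{(n-1,1)}$ and $V_{(n-2,2)}$. Hence, for $n\ge n_0$, all these exclusion processes have the same gap as the block shuffle. The constant $n_0$ is effective but very large.
\end{remark}

Two other results are close in spirit. For walks driven by one conjugacy class, and $n$ large, Parzanchevski and Puder \cite{PP} showed that the second eigenvalue is approximately that of the action on $4$-tuples. For graphs, Alon \cite{Alon} proved that $\lambda(\mu)\ge ck\gamma$ when $k=n-\mu_1\le n/2$. Nothing like the latter bound holds for hypergraphs. If $w_B=\one_{|B|=n-1}$, then $\lambda(\mu)/\gamma=(n-1)/(n-2)$ whenever $\mu_1\le n-2$. So an argument for Theorem~\ref{th:reps} cannot afford to lose a factor $1+o(1)$.

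\subsection{Proof strategy and further remarks}
Call $k=n-\mu_1$ the \emph{level} of $\mu$. An eigenfunction of level $k$ is a function of $k$ particles, which we regard as a multilinear form. We borrow from \cite{CQS} the idea of measuring it in a supremum norm and letting the dynamics act on its arguments. In \cite{CQS} the arguments follow a Markov process, the hidden model. For shuffles, the exclusion constraint adds correction terms with the opposite sign, and the work consists in controlling them. The octopus inequality is not used.

\subsubsection{Few particles}
Suppose that the particles were independent, given the sequence of updated blocks. Then a product $\phi_1\otimes\cdots\otimes\phi_k$ would remain a product, and each factor would follow the averaging process. For centered $\phi_i$, the mean of $\|\phi_i\|^2$ decays at rate at least $\gamma$; see \cite{AL,CQS}. Two factors thus give the rate $\gamma$, and a third leaves some room. The room is in the power of the norm, and need not be in the rate, because one large block may shrink all the factors at once.

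We exploit it by stopping when a quantity that controls three factors drops below a fixed threshold. A supermartingale then turns any error bound that holds along \emph{every} sequence of updates into a bound on the eigenfunction, however long the stopping takes. The errors caused by exclusion are sums of products in which at least two factors are point masses. We repeat the argument for such products, and the number of point masses goes up at each round. The key input is Proposition~\ref{pr:coherent}, which shows that particles started from fixed sites retain the gain from three factors.

\subsubsection{Many particles}
When $k$ exceeds an absolute constant, we maximize the eigenfunction over product states, with one unit vector per site. The maximizer gives a one-particle test function with variance of order $k$. Symmetrizing three or more vectors that are not parallel strictly reduces the value of the form, which yields the comparison with $\gamma$ block by block. For two vectors this is false, so blocks of size two need a separate device.

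\subsubsection{Open problems}
Caputo's conjecture remains open for $n<n_0$, and in the representation $(n-2,2)$, where there is no third factor. The following example shows that the difficulty is real. Split $[n]$ into pairs, and give equal weights to all unions of $j\ge2$ pairs, so that each site is updated at rate one. Then $\gamma=(1-\frac1j)\frac n{n-2}$. The centered indicator that two particles occupy one of the pairs lies in $V_{(n-2,2)}$, with eigenvalue $(1-\frac1{2j-1})\frac{n-1}{n-2}$. The two corrections have the same order, so a proof for this representation must track sharp constants. It would also be interesting to extend our method to the unitary group \cite{AP}.

\subsection*{Organization of the paper}
Section~\ref{sec:forms} sets up the multilinear forms and reduces both theorems to two propositions. These are proved in Sections~\ref{sec:few} and~\ref{sec:many}, which are independent of each other.

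\section{Particles and multilinear forms}\label{sec:forms}

Sets with at most one site do not contribute to \eqref{eq:gen}, and the full set adds $w_{[n]}$ to every $\lambda(\mu)$ with $\mu\ne(n)$. From now on, a \emph{block} is a set $B$ of size $b$ with $2\le b\le n-1$, and only blocks carry weight.

\subsection{One particle}
On $\C^n$, we write $\|\cdot\|$ and $\|\cdot\|_1$ for the $\ell^2$ and $\ell^1$ norms, and $e_x$ for the standard basis. We let $\phi^\circ$ be $\phi$ minus its mean. The action of $P_B$ on $\C^n$ is denoted by $K_B$; it replaces the coordinates in $B$ by their average. Set
\[
v_B\eqdef\frac{\one_B}b,\qquad \delta_B\eqdef\|v_B^\circ\|^2=\frac1b-\frac1n .
\]
Since $K_B\phi=\phi\one_{B^c}+(\sum_{x\in B}\phi(x))v_B$, we have
\begin{equation}\label{eq:l1}
\|K_B\phi^\circ\|\le\|\phi\one_{B^c}\|+\sqrt{\delta_B}\,\|\phi\one_B\|_1,\qquad \|\phi-K_B\phi\|\le\|\phi\one_B\|\le\|\phi\one_B\|_1 .
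\end{equation}
For a map $\Phi$ from $[n]$ to a Hilbert space, define the unnormalized variances
\[
\var_B(\Phi)\eqdef\|\Phi-K_B\Phi\|^2=\frac1{2b}\sum_{x,y\in B}\|\Phi_x-\Phi_y\|^2,\qquad \var\eqdef\var_{[n]}.
\]
Then $\var(\Phi)=\var_B(\Phi)+\var(K_B\Phi)$, and the definition of $\gamma$ gives
\begin{equation}\label{eq:poincare}
\sum_Bw_B\var_B(\Phi)\ge\gamma\,\var(\Phi).
\end{equation}

\subsection{Several particles}
Let $\Omega_k\subseteq[n]^k$ be the set of tuples with distinct entries. By Young's rule \cite[Section 2.11]{Sagan}, $V_\mu$ contains a nonzero $\fS_A$-invariant vector if and only if $|A|\le\mu_1$. So, if $\mu$ has level $k\ge1$, Frobenius reciprocity shows that $V_\mu$ occurs in $\C^{\Omega_k}$ but not in $\C^{\Omega_{k-1}}$. We identify $V_\mu$ with one of its copies in $\C^{\Omega_k}$ and extend functions by zero to $[n]^k$. Every $F\in V_\mu$ then has the following properties.
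\begin{itemize}
\item[(F1)] $F$ vanishes outside $\Omega_k$.
\item[(F2)] The sum of $F$ over any one coordinate is zero.
\item[(F3)] $P_AF=0$ whenever $|A|>n-k$.
\end{itemize}
Property (F2) holds because summing over a coordinate is an equivariant map to $\C^{\Omega_{k-1}}$.

For a tensor $Z\in(\C^n)^{\otimes k}$, put $F(Z)\eqdef\sum_{\bx}F(\bx)Z(\bx)$. On tensors, $P_B$ applies the same random permutation to all factors, and $F(P_BZ)=(P_BF)(Z)$. For $0\le j\le k$, define
\[
\cN_j(F)\eqdef\max\big\{|F(\phi_1\otimes\cdots\otimes\phi_k)|:\ \|\phi_i\|\le1,\ \text{at least $j$ of the $\phi_i$ are basis vectors}\big\},
\]
and set $\cN_{k+1}(F)\eqdef0$. These numbers are nonincreasing in $j$, and $\cN_j(P_BF)\le\cN_j(F)$.

We shall use M\"obius inversion on set partitions. For finite sets $A,I$ and scalar or vector valued functions $a_i$ on $A$, it reads
\begin{equation}\label{eq:mobius}
\sum_{\bz\in A^I\ \text{distinct}}\ \bigotimes_{i\in I}a_i(z_i)=\sum_{\mathcal P}c_{\mathcal P}\bigotimes_{J\in\mathcal P}\Big(\sum_{z\in A}\bigotimes_{i\in J}a_i(z)\Big).
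\end{equation}
Here $\mathcal P$ runs over the partitions of $I$, and $c_{\mathcal P}=\prod_{J\in\mathcal P}(-1)^{|J|-1}(|J|-1)!$, so that $\sum_{\mathcal P}|c_{\mathcal P}|=|I|!$.

\begin{lemma}[One update]\label{lem:one}
Let $F\in V_\mu$ have level $k$. For every block $B$,
\[
|F(P_B(\phi_1\otimes\cdots\otimes\phi_k))|\le\cN_0(F)\prod_{i=1}^k\|\phi_i\|_B,\qquad \|\phi\|_B\eqdef\|K_B\phi^\circ\|+k\sqrt{\delta_B}\,\|\phi-K_B\phi\| .
\]
\end{lemma}

\begin{proof}
Write $\phi_i=K_B\phi_i+\psi_i$ and expand. Consider the term with $\psi_i$ in the slots $i\in I$, and let $l=|I|$. The other factors are $\fS_B$-invariant, so $P_B$ acts only on $\bigotimes_{i\in I}\psi_i$, which is supported on $B^I$. If $l>b$, the term is zero by (F1). Otherwise, on distinct tuples,
\[
P_B\bigotimes_{i\in I}\psi_i=\kappa_I\,v_B^{\otimes I},\qquad \kappa_I\eqdef\frac{b^l}{l!\binom bl}\sum_{\bz\in B^I\ \text{distinct}}\ \prod_{i\in I}\psi_i(z_i).
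\]
Apply \eqref{eq:mobius}. Partitions with a singleton contribute zero, and each of the other sums is at most $\prod_{i\in I}\|\psi_i\|$ in modulus. Since $\binom bl\ge(b/l)^l$, we get
\begin{equation}\label{eq:kappa}
|\kappa_I|\le k^{l}\prod_{i\in I}\|\psi_i\|,\qquad\text{and}\qquad\kappa_I=0\ \text{ if }l=1 .
\end{equation}
By (F2), all factors may be centered. The term is therefore at most
\[
\cN_0(F)\prod_{i\in I}k\sqrt{\delta_B}\,\|\psi_i\|\prod_{i\notin I}\|K_B\phi_i^\circ\| .
\]
Summing over $I$ proves the lemma.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:reps}}
The next two sections prove the following statements.

\begin{proposition}[Few particles]\label{pr:few}
For every $k\ge3$ there is $n_1(k)$ such that $\lambda(\mu)\ge\gamma$ for all $n\ge n_1(k)$, all weights, and all $\mu$ of level $k$.
\end{proposition}

\begin{proposition}[Many particles]\label{pr:many}
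There is an absolute constant $k_0$ such that $\lambda(\mu)\ge\gamma$ for all $n$, all weights, and all $\mu$ of level at least $k_0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:reps}]
Take $n_0\ge4$ larger than $n_1(k)$ for every $3\le k<k_0$. The two propositions cover all levels $k\ge3$, and level one is the definition of $\gamma$. At level two, only $(n-2,1,1)$ remains. This representation is $\bigwedge^2V_{(n-1,1)}$, the space of antisymmetric matrices $F$ with zero row sums. Here $F(v_B\otimes v_B)=0$, so the expansion in the proof of Lemma~\ref{lem:one} gives $P_BF=K_BFK_B$. In the Hilbert--Schmidt norm,
\[
\langle F,Q_BF\rangle=\|F\|^2-\|K_BFK_B\|^2\ge\|F-K_BF\|^2 .
\]
Applying \eqref{eq:poincare} to the columns of $F$ shows that $\lambda(n-2,1,1)\ge\gamma$. This proves Theorem~\ref{th:reps}, and Theorem~\ref{th:main} follows from \eqref{eq:gaps}.
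\end{proof}

\section{Few particles}\label{sec:few}

Throughout this section, $k\ge3$ is fixed, $F\in V_\mu$ has level $k$, and $\cN_j\eqdef\cN_j(F)$. The letter $C$ denotes constants that depend only on $k$.

Sections~\ref{sec:points} and~\ref{sec:decouple} are deterministic. They concern an arbitrary sequence of blocks $B_1,B_2,\ldots$, for which we write
\[
K_{s,m}\eqdef K_{B_m}\cdots K_{B_{s+1}},\qquad 0\le s\le m .
\]
We use Taylor's formula in the following form. If $1<p\le2$ and the numbers $a_i\ge0$ have mean $\bar a$, then
\begin{equation}\label{eq:convex}
\sum_i(a_i^p-\bar a^p)\ge\frac{p(p-1)}2\sum_i(a_i-\bar a)^2\max(a_i,\bar a)^{p-2},
\end{equation}
where a term with $a_i=\bar a=0$ is read as zero.

\subsection{Particles started from fixed sites}\label{sec:points}
Fix $2\le j\le k$ and distinct sites $x_1,\ldots,x_j$. Define
\[
U_m\eqdef P_{B_m}\cdots P_{B_1}(e_{x_1}\otimes\cdots\otimes e_{x_j}),\qquad \nu_m\eqdef K_{0,m}(e_{x_1}+\cdots+e_{x_j}).
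\]
Thus $U_m$ is the joint law of $j$ particles and $\nu_m$ is their mean occupation. In particular $0\le\nu_m\le1$ and $\|\nu_m\|_1=j$. Let $\bar\nu_s$ be the constant value of $\nu_s$ on $B_s$, and set
\[
\zeta_{s,z}\eqdef e_z-v_{B_s},\qquad z\in B_s .
\]
The first lemma is a form of Liggett's correlation inequality \cite[Chapter VIII]{Liggett}.

\begin{lemma}[Domination]\label{lem:dom}
For every $m$, one has $U_m\le\nu_m^{\otimes j}$ entrywise.
\end{lemma}

\begin{proof}
This is clear for $m=0$. By Maclaurin's inequality, the average of $\nu(z_1)\cdots\nu(z_l)$ over distinct $z_1,\ldots,z_l\in B$ is at most $(\nu(B)/b)^l$ for $\nu\ge0$. Hence $P_B(\nu^{\otimes j})\le(K_B\nu)^{\otimes j}$ on $\Omega_j$, where $U_m$ is supported. The claim follows by induction.
\end{proof}

The next bound is uniform in the number of updates.

\begin{lemma}[Dissipation]\label{lem:diss}
For every $m$ and every $y\in[n]$,
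\[
\sum_{s=1}^m\bar\nu_s^{\,2}\sum_{z\in B_s}(K_{s,m}\zeta_{s,z})(y)^2\le9\,\nu_m(y)^{9/5}.
\]
\end{lemma}

\begin{proof}
Let $g_s\eqdef K_{s,m}^{\mathsf T}e_y\ge0$ and $a\eqdef\nu_m(y)$. Then $g_{s-1}=K_{B_s}g_s$, and the inner sum in the statement equals $\var_{B_s}(g_s)$. Moreover $\sum_xg_s(x)\nu_s(x)=a$, so $\bar\nu_sg_s\le a$ on $B_s$. If $a=0$, every term vanishes. Otherwise, put $p=6/5$ and $\Psi_s\eqdef\sum_x\nu_s(x)g_s(x)^p$. Since $g_{s-1}$ is constant on $B_s$, inequality \eqref{eq:convex} gives
\[
\Psi_s-\Psi_{s-1}=\bar\nu_s\sum_{x\in B_s}\big(g_s(x)^p-g_{s-1}(x)^p\big)\ge\frac3{25}\,a^{p-2}\,\bar\nu_s^{\,3-p}\,\var_{B_s}(g_s).
\]
Now use $\bar\nu_s^{\,3-p}\ge\bar\nu_s^{\,2}$ and sum over $s$, noting that $\Psi_0\ge0$ and $\Psi_m=a$.
\end{proof}

We now bound the value of $F$ on $U_m$ after one more update. The proof compares $U_m$ with independent particles through a Duhamel formula, a classical tool for stirring processes \cite{DP}.

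\begin{proposition}[Gain from three factors]\label{pr:coherent}
Let $B$ be a block, let $\phi_{j+1},\ldots,\phi_k\in\C^n$, and set
\[
R^2\eqdef\|\nu_m\one_{B^c}\|^2+\delta_B\,\nu_m(B)^2 .
\]
Then
\[
|F(P_B(U_m\otimes\phi_{j+1}\otimes\cdots\otimes\phi_k))|\le C\,\cN_0\prod_{i>j}\|\phi_i\|_B\times
\begin{cases}R^{8/5}&\text{if }j=2,\\ R^{13/5}&\text{if }j\ge3.\end{cases}
\]
\end{proposition}

\begin{proof}
Let $G(T)\eqdef F(P_B(T\otimes\phi_{j+1}\otimes\cdots\otimes\phi_k))$ and $M\eqdef\cN_0\prod_{i>j}\|\phi_i\|_B$. By Lemma~\ref{lem:one},
\begin{equation}\label{eq:G}
|G(a_1\otimes\cdots\otimes a_j)|\le M\prod_{l=1}^j\|a_l\|_B .
\end{equation}

\emph{Step 1: a weighted norm.} For vectors supported on $\{\nu_m>0\}$, define $\|a\|_\omega^2\eqdef\sum_y\omega(y)|a(y)|^2$, where
\[
\omega\eqdef1\ \text{ on }B^c,\qquad \omega\eqdef\delta_B\,\nu_m(B)/\nu_m\ \text{ on }B .
\]
By \eqref{eq:l1} and Cauchy--Schwarz, $\|a\|_B\le C\|a\|_\omega$. Also $\|e_y\|_B\le C$ for every $y$, and $\|\nu_m\|_\omega=R\le C$. H\"older's inequality and $b\le1/\delta_B$ give
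\begin{equation}\label{eq:holder}
\sum_y\omega(y)\nu_m(y)^{9/5}\le j^{1/5}\|\nu_m\one_{B^c}\|^{8/5}+\delta_B\,\nu_m(B)^{9/5}b^{1/5}\le CR^{8/5}.
\end{equation}

\emph{Step 2: the error in one update.} Let $E_s\eqdef U_s-K_{B_s}^{\otimes j}U_{s-1}$, so that
\begin{equation}\label{eq:duhamel}
U_m=K_{0,m}^{\otimes j}U_0+\sum_{s=1}^mK_{s,m}^{\otimes j}E_s .
\end{equation}
We claim that $E_s$ is a sum, over pairs of slots $i<i'$ and sites $z\in B_s$, of tensors of the form
\begin{equation}\label{eq:Es}
\zeta_{s,z}\otimes\zeta_{s,z}\otimes T,\qquad |T|\le C\,\bar\nu_s^{\,2}\,\nu_s^{\otimes(j-2)}\ \text{ entrywise},
\end{equation}
where the first two factors occupy the slots $i,i'$.

To see this, write $b_s=|B_s|$, $v=v_{B_s}$ and $\zeta_z=\zeta_{s,z}$. Split $U_{s-1}$ according to the set $I$ of particles lying in $B_s$ and the positions $\by$ of the others. By Lemma~\ref{lem:dom}, such an event has probability at most $(b_s\bar\nu_s)^{|I|}\prod_{l\notin I}\nu_s(y_l)$. It contributes to $E_s$ that multiple of $(D_I-v^{\otimes I})\otimes e_{\by}$, where $D_I$ is the uniform law on distinct tuples in $B_s^I$. Substituting $e_z=v+\zeta_z$, we find
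\[
D_I-v^{\otimes I}=\sum_{\emptyset\ne J\subseteq I}\frac{1}{|J|!\binom{b_s}{|J|}}\ v^{\otimes(I\setminus J)}\otimes\sum_{\bz\in B_s^J\ \text{distinct}}\ \bigotimes_{i\in J}\zeta_{z_i}.
\]
Apply \eqref{eq:mobius} to the last sum. As $\sum_z\zeta_z=0$, only partitions without singletons survive. In each of them, select one part and two of its slots $i<i'$. The entries of $\zeta_z$ are at most $1$ in modulus, and those of $\sum_{z'}\zeta_{z'}^{\otimes l}$ are at most $2$. So the term has the form $\sum_z\zeta_z\otimes\zeta_z\otimes T_z$, with $|T_z|\le Cb_s^{-|I|}\one_{B_s}^{\otimes(|I|-2)}$. Multiplying by the probability above proves \eqref{eq:Es}.

\emph{Step 3: summation.} The matrix $K_{s,m}$ is nonnegative and maps $\nu_s$ to $\nu_m$. So it maps the tensor in \eqref{eq:Es} to $a\otimes a\otimes T'$, with
\[
a=K_{s,m}\zeta_{s,z},\qquad |T'|\le C\,\bar\nu_s^{\,2}\,\nu_m^{\otimes(j-2)} .
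\]
We may assume that $\bar\nu_s>0$, and then $a$ is supported on $\{\nu_m>0\}$. If $j=2$, \eqref{eq:G} bounds the value of $G$ by $CM\bar\nu_s^{\,2}\|a\|_\omega^2$. If $j\ge3$, expand $j-3$ slots of $T'$ in the standard basis. What remains in the last slot is dominated by a multiple of $\nu_m$, and these multiples add up to at most $C\bar\nu_s^{\,2}$. This gives the same bound with an extra factor $R$. By Lemma~\ref{lem:diss} and \eqref{eq:holder},
\[
\sum_{s=1}^m\bar\nu_s^{\,2}\sum_{z\in B_s}\|K_{s,m}\zeta_{s,z}\|_\omega^2\le CR^{8/5}.
\]
Finally, the first term in \eqref{eq:duhamel} is a product of vectors between $0$ and $\nu_m$. It contributes at most $CMR^{j}$, which is within the stated bound because $R\le C$.
\end{proof}

\subsection{Decoupling the other particles}\label{sec:decouple}
We now also allow $j=0$, in which case $U_m$ is the scalar $1$. For $j\in\{0\}\cup\{2,\ldots,k\}$, set
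\[
j'\eqdef\max(j+1,2).
\]
Let $\phi_{j+1},\ldots,\phi_k$ have norm at most one, and define
\begin{equation}\label{eq:Z}
\phi_{i,m}\eqdef K_{0,m}\phi_i,\qquad Z_m\eqdef U_m\otimes\phi_{j+1,m}\otimes\cdots\otimes\phi_{k,m}.
\end{equation}
In $Z_m$, the first $j$ particles evolve exactly and the others evolve independently. The error made in this way involves at least $j'$ point masses.

\begin{proposition}[Decoupling]\label{pr:decouple}
There is a nondecreasing sequence $A_m\in[0,k+1]$, with $A_m$ depending only on $Z_0$ and $B_1,\ldots,B_m$, such that
\[
|F(P_{B_m}Z_{m-1})-F(Z_m)|\le C\sqrt{\cN_0\,\cN_{j'}}\,(A_m-A_{m-1}),\qquad m\ge1 .
\]
\end{proposition}

\begin{proof}
For $j\ge2$, let $p\eqdef1+\frac1{2(j-1)}$ and
\[
A_m\eqdef\Big(1-\sum_{\by}U_m(\by)^p\Big)+\sum_{i>j}\big(1-\|\phi_{i,m}\|^2\big).
\]
For $j=0$, omit the first bracket. Each bracket lies in $[0,1]$ and is nondecreasing in $m$.

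Fix $m$. Write $B=B_m$, $U=U_{m-1}$, $\bar U=U_m$ and $\psi_i=\phi_{i,m-1}-\phi_{i,m}$. Then $\sum_i\|\psi_i\|^2\le A_m-A_{m-1}$. Expand $F(P_BZ_{m-1})$ according to the set $I\subseteq\{j+1,\ldots,k\}$ of slots that carry $\psi_i$ in place of $\phi_{i,m}$. The term $I=\emptyset$ is $F(Z_m)$. For $I\ne\emptyset$, the term equals
\begin{equation}\label{eq:term}
\sum_{\by\in\Omega_j}U(\by)\,h(\by)\,\Sigma(\by),\qquad \Sigma(\by)\eqdef\sum_{\bz\in(B\setminus\by)^I\ \text{distinct}}\ \prod_{i\in I}\psi_i(z_i).
\end{equation}
Here $h(\by)$ is the value of $P_BF$ with $e_{\by}$ in the first $j$ slots, $e_{\bz}$ in the slots $I$, and $\phi_{i,m}$ in the others. By symmetry, it does not depend on the choice of distinct $\bz$ in $B\setminus\by$. If there is no such $\bz$, we set $h(\by)=0$. The function $h$ is $\fS_B$-invariant, and $|h|\le\cN_{j+|I|}$.

Suppose first that $|I|\ge2$. The sum of $\psi_i$ over $B\setminus\by$ is at most $j\|\psi_i\|$ in modulus. So \eqref{eq:mobius} gives $|\Sigma|\le C\prod_{i\in I}\|\psi_i\|\le C\sum_i\|\psi_i\|^2$. Thus \eqref{eq:term} is at most $C\cN_{j'}(A_m-A_{m-1})$ in modulus, as required.

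Now let $I=\{i\}$ and $\psi=\psi_i$. Then $\Sigma(\by)=-\sum_{l\le j}\psi(y_l)$, which vanishes if $j=0$. Assume $j\ge2$, and consider the summand $l=1$; the others are identical. Since $\bar Uh$ is $\fS_B$-invariant and $K_B\psi=0$, we may replace $U$ by $U-\bar U$. By Lemma~\ref{lem:dom}, $\max(U,\bar U)\le\alpha^{\otimes j}$, where $\alpha\eqdef\max(\nu_{m-1},\nu_m)$ satisfies $\alpha\le1$ and $\|\alpha\|_1\le2j$. Apply Cauchy--Schwarz, and then \eqref{eq:convex} on each $\fS_B$-orbit. This gives
\begin{equation}\label{eq:cs}
\Big|\sum_{\by}(U-\bar U)(\by)h(\by)\psi(y_1)\Big|^2\le C(A_m-A_{m-1})\,\|\psi\|^2\max_{y_1}H(2-p),
\end{equation}
where, for fixed $y_1$, and with $h=0$ outside $\Omega_j$,
\[
H(\beta)\eqdef\sum_{y_2,\ldots,y_j}|h(\by)|^2\prod_{l=2}^j\alpha(y_l)^\beta .
\]
Clearly $H(1)\le C\cN_{j+1}^2$. Next, the sum of $|h|^2$ over any one coordinate is at most $2\cN_0^2$. Indeed, when the other coordinates are fixed, two choices of $z$ suffice to compute all the values of $h$. With $\beta_0\eqdef1-\frac1{j-1}$, the inequality of arithmetic and geometric means gives
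\[
\prod_{l=2}^j\alpha(y_l)^{\beta_0}\le\sum_{l=2}^j\ \prod_{l'\ne1,l}\alpha(y_{l'}) .
\]
In the $l$-th term on the right, sum first over $y_l$. This shows that $H(\beta_0)\le C\cN_0^2$. Since $2-p$ is the midpoint of $\beta_0$ and $1$, Cauchy--Schwarz yields $H(2-p)\le C\cN_0\cN_{j+1}$. Inserting this into \eqref{eq:cs} completes the proof.
\end{proof}

\subsection{A one-particle supermartingale}
We may assume that $W\eqdef\sum_Bw_B>0$. Let $B$ be a random block with law $w/W$, and put
\[
\Lambda_1\eqdef1-\gamma/W\ge0 .
\]
By \eqref{eq:poincare}, $\E\|K_B\xi\|^2\le\Lambda_1\|\xi\|^2$ for every centered vector $\xi$. The next lemma builds one quantity with this same decay that controls three vectors and also the size of the block.

\begin{lemma}\label{lem:gauge}
For any centered $\xi_1,\xi_2,\xi_3\in\C^n$ there is a function $\pi$ from blocks to $(0,1]$ such that $\E\,\pi(B)\le\Lambda_1$ and, for every block $B$,
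\[
\prod_{i=1}^3\|K_B\xi_i\|\le\pi(B)^{4/3}\prod_{i=1}^3\|\xi_i\|,\qquad \|K_B\xi_i\|^2\le4\pi(B)\|\xi_i\|^2,\qquad \delta_B\le500\,\pi(B).
\]
\end{lemma}

\begin{proof}
Normalize each $\xi_i$, replacing it by any centered unit vector if it is zero. For a centered unit vector $\xi$, let $\chi\eqdef(|\xi|^2)^\circ$, so that $\|\chi\|\le1$. Define
\[
\pi_\xi(B)\eqdef\frac{\|K_B\xi\|^2+\frac1{100}\|K_B\chi\|^2}{1+\frac1{100}\|\chi\|^2},\qquad \pi\eqdef\tfrac13(\pi_{\xi_1}+\pi_{\xi_2}+\pi_{\xi_3}).
\]
Then $\E\,\pi_\xi(B)\le\Lambda_1$. Write $\|K_B\xi\|^2=1-q$. Since $\var_B(\chi)\le4\var_B(\xi)=4q$, we have
\[
\pi_\xi(B)\ge\frac{1-q}{1.01}\qquad\text{and}\qquad\pi_\xi(B)\ge1-1.04\,q .
\]
The first bound gives the second inequality of the lemma. It also gives $\pi_\xi(B)\ge(1-q)^{9/8}$ for $q\ge1/2$. For $q\le1/2$, the same follows from the second bound, because $(1-q)^{9/8}\le(1-q)(1-q/8)\le1-\frac{17}{16}q$. Thus
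\[
\pi(B)\ge\prod_i\pi_{\xi_i}(B)^{1/3}\ge\prod_i\|K_B\xi_i\|^{3/4},
\]
which is the first inequality of the lemma.

The third one is clear for $\pi_\xi$ when $1-q\ge\delta_B/2$. Otherwise $t\eqdef\|\xi\one_{B^c}\|^2\le\delta_B/2$, and
\[
\sqrt{\delta_B}\,\|K_B\chi\|\ge\langle\chi,v_B^\circ\rangle=\frac{1-t}b-\frac1n\ge\frac{\delta_B}2 .
\]
Hence $\pi_\xi(B)\ge\delta_B/404$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:few}}
Suppose that $\lambda(\mu)<\gamma$, and let $F\neq0$ be a corresponding eigenfunction. Put $\Lambda\eqdef1-\lambda(\mu)/W>\Lambda_1$. Then
\begin{equation}\label{eq:eigen}
\E\,F(P_BZ)=\Lambda F(Z)\qquad\text{for every tensor }Z .
\end{equation}
We shall prove that, for all $j\in\{0\}\cup\{2,\ldots,k\}$ and all $\eta\in(0,1)$,
\begin{equation}\label{eq:step}
\frac{\cN_j}{\cN_0}\le C\eta^{1/15}+\frac C\eta\Big(n^{-1/5}+\sqrt{\cN_{j'}/\cN_0}\Big).
\end{equation}
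This implies the proposition. Indeed, choosing $\eta$ suitably gives
\[
\cN_j/\cN_0\le C\big(n^{-1/5}+\sqrt{\cN_{j'}/\cN_0}\,\big)^{1/16}.
\]
Start from $\cN_{k+1}=0$ and use this bound for $j=k,k-1,\ldots,2$, and then for $j=0$. The result is $1\le Cn^{-c}$, with $c>0$ depending only on $k$. This is false for $n\ge n_1(k)$.

To prove \eqref{eq:step}, we may assume that $\cN_j>0$. Take a product $Z_0$ that attains $\cN_j$. After permuting the arguments of $F$, it is of the form \eqref{eq:Z}. The sites $x_1,\ldots,x_j$ are distinct by (F1), and the $\phi_i$ may be taken centered by (F2).

\emph{Step 1: the stopping time.} Let $B_1,B_2,\ldots$ be independent blocks with law $w/W$. For $i=1,2,3$, define the centered vectors
\[
\xi_{i,m}\eqdef\nu_m^\circ\ \text{ if }i\le j,\qquad \xi_{i,m}\eqdef\phi_{i,m}\ \text{ if }i>j .
\]
Let $\pi_m$ be the value at $B_m$ of the function that Lemma~\ref{lem:gauge} associates with $(\xi_{i,m-1})_{i\le3}$. Set
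\[
r_m\eqdef\pi_1\cdots\pi_m,\qquad Y_m\eqdef\Lambda^{-m}r_m,\qquad \tau\eqdef\inf\{m:r_m\le\eta\}.
\]
Then $Y_m$ is a nonnegative supermartingale with $Y_0=1$ and $\E\,Y_m\le(\Lambda_1/\Lambda)^m$. Moreover,
\begin{equation}\label{eq:rho}
\prod_{i=1}^3\|\xi_{i,m}\|\le C\,r_m^{4/3}.
\end{equation}
Write $\mathcal D_m\eqdef F(P_{B_m}Z_{m-1})-F(Z_m)$. Iterating \eqref{eq:eigen} gives, for every $N\ge1$,
\begin{equation}\label{eq:stopped}
F(Z_0)=\E\Big[\Lambda^{-\tau}F(P_{B_\tau}Z_{\tau-1})\one_{\tau\le N}\Big]+\E\Big[\sum_{m\le N,\ m<\tau}\Lambda^{-m}\mathcal D_m\Big]+\E\Big[\Lambda^{-N}F(Z_N)\one_{\tau>N}\Big].
\end{equation}
For $m<\tau$ we have $\Lambda^{-m}\le Y_m/\eta$. As $|F(Z_N)|\le\cN_0$, the last term tends to zero when $N\to\infty$.

\emph{Step 2: the errors.} Let $A_m$ be as in Proposition~\ref{pr:decouple}. The process
\[
Y_m(k+1-A_m)+\sum_{s\le m}Y_s(A_s-A_{s-1})
\]
has increments $(Y_m-Y_{m-1})(k+1-A_{m-1})$, so it is a supermartingale. Hence
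\[
\E\sum_{s\ge1}Y_s(A_s-A_{s-1})\le k+1 .
\]
The middle term in \eqref{eq:stopped} is therefore at most $C\eta^{-1}\sqrt{\cN_0\cN_{j'}}$ in modulus.

\emph{Step 3: the last update.} Work on the event $\tau=m$, and write $B=B_m$ and $\pi=\pi_m$. For $i=1,2,3$, set $f_i\eqdef\|\phi_{i,m-1}\|_B$ if $i>j$. If $i\le j$, let $f_i$ be the number $R$ of Proposition~\ref{pr:coherent}, computed from $\nu_{m-1}$. These quantities, and all the $\|\phi_{i,m-1}\|_B$, are at most $C$. So Lemma~\ref{lem:one} for $j=0$, and Proposition~\ref{pr:coherent} for $j\ge2$, give
\[
|F(P_BZ_{m-1})|\le C\,\cN_0\,(f_1f_2f_3)^{4/5}.
\]
Let $\varepsilon_B\eqdef(n-b)/n^2\le\min(\delta_B,1/n)$. Writing $\nu_{m-1}=\nu_{m-1}^\circ+j/n$, and using $b\delta_B\le1$ and $\delta_Bb^2/n^2\le\varepsilon_B$, we find
\[
R\le2\|K_B\nu_{m-1}^\circ\|+2j\sqrt{\varepsilon_B}.
\]
In all cases, Lemma~\ref{lem:gauge} then yields
\[
f_i\le C\big(\sqrt\pi\,\|\xi_{i,m-1}\|+\sqrt{\varepsilon_B}\big)\le C\sqrt\pi,\qquad \sqrt{\varepsilon_B}\le C\,n^{-1/4}\pi^{1/4}.
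\]
Together with \eqref{eq:rho}, this shows that
\[
f_1f_2f_3\le C\big(\pi^{3/2}r_{m-1}^{4/3}+\pi\sqrt{\varepsilon_B}\big)\le C\big(r_m^{4/3}+n^{-1/4}\pi^{5/4}\big).
\]
Since $r_m\le\eta<r_{m-1}$, we have $\pi\le r_m/\eta$, and so
\[
|F(P_BZ_{m-1})|\le C\,\cN_0\big(r_m^{16/15}+n^{-1/5}\pi\big)\le C\,\cN_0\,r_m\big(\eta^{1/15}+n^{-1/5}/\eta\big).
\]
By optional stopping, $\E[Y_\tau\one_{\tau\le N}]\le1$. Hence the first term in \eqref{eq:stopped} is at most $C\cN_0(\eta^{1/15}+n^{-1/5}/\eta)$ in modulus. This proves \eqref{eq:step}, and with it Proposition~\ref{pr:few}.\qed

\section{Many particles}\label{sec:many}

In this section all constants are absolute, $\mu$ has level $k$, and $k$ is assumed to be large. Note that $n>k$.

\subsection{Product states}
Let $\theta=(\theta_x)_{x\in[n]}$ be a family of vectors in $\C^{k+1}$, with coordinates numbered $0,\ldots,k$. For $F\in V_\mu$, define
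\[
\widehat F(\theta)\eqdef\sum_{\bx\in\Omega_k}F(\bx)\prod_{i=1}^k\theta_{x_i}(i)\prod_{y\notin\bx}\theta_y(0).
\]
This is linear in each $\theta_x$, and $\widehat{P_BF}(\theta)$ is the average of $\widehat F$ over the rearrangements of $(\theta_x)_{x\in B}$. We call $\theta$ a \emph{state} if all the $\theta_x$ are unit vectors, and we let $\|F\|_\vee$ be the maximum of $|\widehat F|$ over states. If $\theta_x=(1,\phi_1(x),\ldots,\phi_k(x))$, then $\widehat F(\theta)=F(\phi_1\otimes\cdots\otimes\phi_k)$. It follows that
\begin{equation}\label{eq:N0}
\cN_0(F)\le e^{k/2}\|F\|_\vee .
\end{equation}

For a unit vector $a$, let $[a]\eqdef aa^*$. We give matrices the Hilbert--Schmidt norm. To a state $\theta$ we associate
\[
\Theta_x\eqdef[\theta_x],\qquad s_x\eqdef1-|\theta_x(0)|^2,\qquad s(\theta)\eqdef\sum_xs_x .
\]
Comparing each $\Theta_x$ with $[e_0]$ shows that $\var(\Theta)\le2s(\theta)$.

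\begin{lemma}\label{lem:schwarz}
For every $F\in V_\mu$ and every state $\theta$,
\[
|\widehat F(\theta)|\le2^ke^{-3s(\theta)/8}\,\|F\|_\vee,\qquad |\widehat F(\theta)|\le\big(e\,\var(\Theta)/k\big)^{k/2}\,\|F\|_\vee .
\]
\end{lemma}

\begin{proof}
Halving the coordinates $1,\ldots,k$ of every $\theta_x$ multiplies $\widehat F(\theta)$ by $2^{-k}$. It changes the squared norm of $\theta_x$ to $1-\frac34s_x$. This proves the first bound.

For the second, let $v\eqdef\var(\Theta)$; we may assume that $v<k$. Let $a$ be a unit top eigenvector of $\sum_x\Theta_x$. This matrix has trace $n$, so
\[
\sum_x\big(1-|\langle a,\theta_x\rangle|^2\big)\le n-\frac1n\Big\|\sum_x\Theta_x\Big\|^2=v .
\]
Multiply the component of each $\theta_x$ orthogonal to $a$ by $t\in\C$. Then $\widehat F$ becomes a polynomial in $t$, bounded by $\|F\|_\vee e^{|t|^2v/2}$. By (F3), $\widehat F$ vanishes whenever more than $n-k$ of its arguments are multiples of $a$. Hence the polynomial is divisible by $t^k$. The maximum principle on the disk $|t|^2\le k/v$ gives the claim. If $v=0$, let the radius tend to infinity.
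\end{proof}

The next estimate handles blocks that carry almost all of the variance.

\begin{lemma}\label{lem:saturated}
Let $\theta$ be a state with $s(\theta)\le2k$, and let $B$ be a block with $\var_B(\Theta)\ge2$. With $\Delta\eqdef\var(K_B\Theta)$,
\[
|\widehat{P_BF}(\theta)|\le\big(350\,k^{3/2}\sqrt\Delta\,\big)^k\,\|F\|_\vee .
\]
\end{lemma}

\begin{proof}
Let $\Theta_B$ be the mean of $\Theta$ on $B$. For every $x$,
\[
\|\Theta_x-\Theta_B\|\ge1-\|\Theta_B\|\ge\tfrac12(1-\|\Theta_B\|^2)=\frac{\var_B(\Theta)}{2b}\ge\frac1b .
\]
Therefore $\Delta\ge\frac bn\sum_{x\notin B}\|\Theta_x-\Theta_B\|^2\ge\delta_B$.

Adjust the phases so that $\theta_x=(t_x,u_x)$ with $t_x\ge0$ and $u_x\in\C^k$. If $s_x\le\frac12$, write $\theta_x=t_x(1,u_x/t_x)$. At the other sites, of which there are at most $4k$, write $\theta_x=(1,u_x)-(1-t_x)(1,0)$. By multilinearity, $\widehat{P_BF}(\theta)$ is a combination of at most $2^{4k}$ values $(P_BF)(\phi_1\otimes\cdots\otimes\phi_k)$, with coefficients at most one in modulus. In each of them,
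\[
\|\phi_i\|^2\le4k,\qquad |\phi_i(x)-\Theta_x(i,0)|\le2s_x .
\]
Both $x\mapsto\Theta_x(i,0)$ and $x\mapsto1-s_x$ are entries of $\Theta$. So, after centering, their images under $K_B$ have norm at most $\sqrt\Delta$. In particular,
\[
\Big(\sum_{x\notin B}s_x^2\Big)^{1/2}\le\sqrt\Delta+\frac{2k}n\sqrt{n-b}\le\sqrt\Delta+2k\sqrt{\delta_B}.
\]
By \eqref{eq:l1},
\[
\|\phi_i\|_B\le3\sqrt\Delta+(8k+2k^{3/2})\sqrt{\delta_B}\le13\,k^{3/2}\sqrt\Delta .
\]
Lemma~\ref{lem:one} and \eqref{eq:N0} complete the proof, since $16\cdot13\sqrt e\le350$.
\end{proof}

\subsection{Symmetrizing two or three vectors}
Let $a,a'$ be unit vectors, and change the phase of $a'$ so that $\langle a,a'\rangle\ge0$. There are orthonormal vectors $f_0,f_1$ and a number $t\in[0,\frac12]$ such that $a,a'=\sqrt{1-t}\,f_0\pm\sqrt t\,f_1$. Then
\begin{equation}\label{eq:merge}
\tfrac12(a\otimes a'+a'\otimes a)=(1-t)\,f_0\otimes f_0-t\,f_1\otimes f_1,\qquad \tfrac12([a]+[a'])=(1-t)[f_0]+t[f_1].
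\end{equation}
Moreover $\langle a,a'\rangle=1-2t$ and $\frac12\|[a]-[a']\|^2=4t(1-t)$. To \emph{merge} $a$ and $a'$ means to replace both by $f_0$ with probability $1-t$, and both by $f_1$ with probability $t$. By \eqref{eq:merge}, symmetrizing a pair amounts to merging it, multiplying by a phase, and taking the expectation.

By a theorem of Banach \cite{Banach}, a symmetric form on a Hilbert space attains its norm on equal vectors. In the complex case and in degree at least three, it does so only on parallel vectors \cite{HKW,CR}. We need a quantitative version of this fact.

\begin{lemma}\label{lem:triple}
Let $A$ be a symmetric trilinear form on $\C^{k+1}$ with $|A|\le1$ on unit vectors. For all unit vectors $\theta_1,\theta_2,\theta_3$,
\[
|A(\theta_1,\theta_2,\theta_3)|\le1-c_0\var_{\{1,2,3\}}(\Theta),\qquad c_0\eqdef1/5760 .
\]
\end{lemma}

\begin{proof}
We first bound $A(a,a,a')$ for unit vectors $a,a'$. Write $a'=\alpha a+\beta u$, with $u$ a unit vector orthogonal to $a$. Let $A_l$ be the value of $A$ on $l$ copies of $u$ and $3-l$ copies of $a$. For $|z|=\frac12$, the linear form $A(a+zu,a+zu,\cdot)$ has norm at most $\frac54$. Thus
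\[
|A_0+2A_1z+A_2z^2|^2+|A_1+2A_2z+A_3z^2|^2\le\tfrac{25}{16}.
\]
Averaging over $z$ gives $|A_0|^2+2|A_1|^2\le\frac{25}{16}$. If $|\alpha|^2\le\frac14$, Cauchy--Schwarz yields
\[
|A(a,a,a')|^2\le\tfrac{25}{16}\big(|\alpha|^2+\tfrac12|\beta|^2\big)\le\tfrac{125}{128}\le\big(1-\tfrac1{90}\big)^2 .
\]
If $\frac14\le|\alpha|^2\le\frac12$, apply \eqref{eq:merge} to the last two arguments. Here $|\langle f_1,a\rangle|^2=t\in[\frac18,\frac14]$, so the previous bound applies to $A(a,f_1,f_1)$. We conclude that $|A(a,a,a')|\le1-\frac1{720}$ whenever $|\langle a,a'\rangle|^2\le\frac12$.

Now order the $\theta_i$ so that $\|\Theta_1-\Theta_2\|$ is the largest of the three distances, and apply \eqref{eq:merge} to $\theta_1,\theta_2$. One of $|\langle f_0,\theta_3\rangle|^2$ and $|\langle f_1,\theta_3\rangle|^2$ is at most $\frac12$, and both weights in \eqref{eq:merge} are at least $t$. Hence $|A(\theta_1,\theta_2,\theta_3)|\le1-t/720$. Finally, $\var_{\{1,2,3\}}(\Theta)\le\|\Theta_1-\Theta_2\|^2\le8t$.
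\end{proof}

\subsection{Reduction to a matching}
Lemma~\ref{lem:triple} has no analogue for two vectors. We therefore trade most blocks of size two for triples. Inequalities between group algebra elements are meant in every unitary representation.

\begin{lemma}\label{lem:matching}
There are a matching $\cM$ and nonnegative weights $w'$, supported on $\cM$ and on triples, such that
\[
\frac1{32}\sum_{|B|=2}w_BQ_B\le\sum_Bw'_BQ_B\le\sum_{|B|=2}w_BQ_B .
\]
\end{lemma}

\begin{proof}
Write $L$ for the right-hand side, and let $d_x\eqdef\sum_{y\ne x}w_{xy}$. The pairs with $w_{xy}>\frac12\max(d_x,d_y)$ form a matching $\cM$. Set
\[
L_\triangle\eqdef\sum_{x:\,d_x>0}\ \sum_{\{y,z\}\not\ni x}\frac{w_{xy}w_{xz}}{d_x}\,Q_{xyz},
\]
where $y\neq z$. In the nontrivial irreducible representations of $\fS_3$, the eigenvalues of $Q_{xy}+Q_{xz}$ are $\frac12,\frac32,2$. So $\frac12(Q_{xy}+Q_{xz})\le Q_{xyz}\le2(Q_{xy}+Q_{xz})$. It follows that $L_\triangle$ lies between $\frac12$ and $2$ times
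\[
\sum_{x:\,d_x>0}\ \sum_{y\ne x}w_{xy}\Big(1-\frac{w_{xy}}{d_x}\Big)Q_{xy}.
\]
Hence $\frac14\sum_{e\notin\cM}w_eQ_e\le L_\triangle\le4L$, where $e$ runs over pairs. The element $\frac12\sum_{e\in\cM}w_eQ_e+\frac18L_\triangle$ has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{pr:many}}
Let $w^\sharp_B\eqdef w'_B+w_B\one_{|B|\ge3}$. Let $\lambda^\sharp$ be the smallest eigenvalue of $\sum_Bw^\sharp_BQ_B$ on $V_\mu$, with eigenfunction $F\neq0$. By Lemma~\ref{lem:matching}, $\lambda^\sharp\le\lambda(\mu)$. So it suffices to prove that $\lambda^\sharp\ge\gamma$.

\emph{Step 1: the maximizer.} For a state $\theta$ and a set of pairs $S\subseteq\cM$, put
\[
P_S\eqdef\prod_{e\in S}P_e,\qquad \beta_e\eqdef\var_e(\Theta),\qquad \beta(S)\eqdef\sum_{e\in S}\beta_e\le\var(\Theta).
\]
Let $\epsilon\eqdef c_0/8$, and choose $(S,\theta)$ to attain
\begin{equation}\label{eq:max}
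\cN\eqdef\max_{S,\theta}\ e^{\epsilon\beta(S)}\,|\widehat{P_SF}(\theta)| .
\end{equation}
The exponential factor rewards the symmetrization of a pair. It stands in for the missing two-vector version of Lemma~\ref{lem:triple}.

Since $\cN\ge\|F\|_\vee\ge\|P_SF\|_\vee$, we have $|\widehat{P_SF}(\theta)|\ge e^{-\epsilon\var(\Theta)}\|P_SF\|_\vee>0$. Apply Lemma~\ref{lem:schwarz} to $P_SF$, recalling that $\var(\Theta)\le2s(\theta)$. The two bounds give, in turn,
\begin{equation}\label{eq:size}
s(\theta)\le2k,\qquad k/3\le\var(\Theta)\le4k .
\end{equation}
Define
\[
p(B)\eqdef\frac{|\widehat{P_SP_BF}(\theta)|}{|\widehat{P_SF}(\theta)|}.
\]
Applying $P_S$ to the eigenvalue equation and evaluating at $\theta$, we obtain
\begin{equation}\label{eq:drift}
\lambda^\sharp\ge\sum_Bw^\sharp_B\,(1-p(B)).
\end{equation}

\emph{Step 2: the test function.} Let $\Theta^\star$ be obtained from $\Theta$ by merging all the pairs in $S$ independently. By \eqref{eq:merge}, its mean $\bar\Theta$ is $\Theta$ averaged on each pair of $S$. The common value on $e\in S$ has variance $\beta_e/2$. Thus, for every $A\subseteq[n]$,
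\begin{equation}\label{eq:D}
D(A)\eqdef\E\,\var_A(\Theta^\star)=\var_A(\bar\Theta)+\sum_{e\in S}\frac{\beta_e}2\var_A(\one_e).
\end{equation}
In particular, $V\eqdef D([n])=\var(\Theta)-\frac2n\beta(S)$ lies in $[k/6,4k]$. Setting $q(B)\eqdef D(B)/V$, we get from \eqref{eq:poincare}
\begin{equation}\label{eq:q}
\sum_Bw_B\,q(B)\ge\gamma .
\end{equation}

\emph{Step 3: the gain from one block.} We claim that
\begin{equation}\label{eq:gain}
p(B)\le e^{-\epsilon D(B)}\qquad\text{if $B\in\cM$ or $|B|\ge3$}.
\end{equation}
If $B\in S$, then $p(B)=1$ and $D(B)=0$. If $B\in\cM\setminus S$, then $D(B)=\beta_B$, and \eqref{eq:gain} follows by comparing with $(S\cup\{B\},\theta)$ in \eqref{eq:max}.

Let $b\ge3$. Split $S$ into $S_0,S_1,S_2$, according to whether a pair has $0$, $1$ or $2$ sites in $B$. Then $P_SP_BF=P_{S_1}G$, where $G\eqdef P_BP_{S_0}F$ is $\fS_B$-invariant. By \eqref{eq:max}, $|\widehat G|\le\cN e^{-\epsilon\beta(S_0)}$ on all states that agree with $\theta$ on the pairs of $S_0$. Let $T_1,T_2,\ldots$ be disjoint triples in $B$. Applying Lemma~\ref{lem:triple} to one triple at a time, we find that every such state $\theta'$ satisfies
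\[
|\widehat G(\theta')|\le\cN e^{-\epsilon\beta(S_0)}\prod_l\big(1-c_0\var_{T_l}(\Theta')\big).
\]
Now let $\theta'$ be obtained from $\theta$ by merging the pairs of $S_1$ independently. By \eqref{eq:merge}, $|\widehat{P_{S_1}G}(\theta)|\le\E|\widehat G(\theta')|$. The variables $\Theta'_x$, $x\in B$, are independent, so
\[
|\widehat{P_SP_BF}(\theta)|\le\cN e^{-\epsilon\beta(S_0)}\exp\Big(-c_0\sum_l\E\,\var_{T_l}(\Theta')\Big).
\]
Put $D'\eqdef\E\,\var_B(\Theta')$. The average of $\var_T$ over all triples $T\subseteq B$ is $\frac2{b-1}\var_B$, and $\lfloor b/3\rfloor\ge\frac{b-1}4$. So the triples can be chosen to make the sum in the exponent at least $D'/2$. Moreover,
\[
D'=\var_B(\bar\Theta)+\tfrac12\big(1-\tfrac1b\big)\beta(S_1)+\beta(S_2).
\]
Comparing with \eqref{eq:D} gives $D'\ge D(B)$, and clearly $\beta(S_1)+\beta(S_2)\le3D'$. Therefore
\[
p(B)\le\exp\big(\epsilon\beta(S_1)+\epsilon\beta(S_2)-\tfrac{c_0}2D'\big)\le e^{-\epsilon D'}\le e^{-\epsilon D(B)},
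\]
which proves \eqref{eq:gain}.

\emph{Step 4: comparison with one particle.} If $w'_B>0$, then $D(B)\le3$. So, for large $k$, \eqref{eq:gain} gives
\begin{equation}\label{eq:small}
1-p(B)\ge\tfrac\epsilon2D(B)\ge\tfrac{\epsilon k}{12}\,q(B)\ge32\,q(B).
\end{equation}
We next show that, for large $k$,
\begin{equation}\label{eq:large}
1-p(B)\ge q(B)\qquad\text{whenever }|B|\ge3 .
\end{equation}
Write $u\eqdef1-q(B)$. If $u\ge k^{-12}$, then $\log(1/u)\le24\,q(B)\log k\le\epsilon V q(B)$, and \eqref{eq:large} follows from \eqref{eq:gain}.

Suppose that $u<k^{-12}$. For a pair $e\not\subseteq B$ we have $\var(K_B\one_e)\ge1-\frac4n\ge\frac12$. So \eqref{eq:D} gives
\[
Vu\ge\var(K_B\bar\Theta)+\frac14\sum_{e\in S,\ e\not\subseteq B}\beta_e .
\]
Let $\theta'$ be obtained from $\theta$ by exchanging the two vectors in some of the pairs of $S$. Then $\Theta'-\bar\Theta$ is a sum of disjointly supported pieces, one for each $e\in S$. The piece on $e$ has squared norm $\beta_e$, and $K_B$ annihilates it if $e\subseteq B$. Hence
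\[
\var(K_B\Theta')\le2\var(K_B\bar\Theta)+2\sum_{e\in S,\ e\not\subseteq B}\beta_e\le8Vu\le32ku\le1 .
\]
By \eqref{eq:size}, $s(\theta')\le2k$ and $\var_B(\Theta')\ge k/3-1\ge2$, so Lemma~\ref{lem:saturated} applies to $\theta'$. Now $\widehat{P_SP_BF}(\theta)$ is the average of $\widehat{P_BF}(\theta')$ over all such $\theta'$, and $\|F\|_\vee\le\cN\le e^{4\epsilon k}|\widehat{P_SF}(\theta)|$. For $k\ge2000$, we conclude that
\[
p(B)\le\big(2000\,k^2\sqrt u\,\big)^k\le u^{k/4}\le u .
\]
This proves \eqref{eq:large}.

Finally, combine \eqref{eq:drift}, \eqref{eq:small} and \eqref{eq:large}. Then apply the first inequality of Lemma~\ref{lem:matching} to the function $\Theta^\star$, and use \eqref{eq:q}:
\[
\lambda^\sharp\ge32\sum_Bw'_B\,q(B)+\sum_{|B|\ge3}w_B\,q(B)\ge\sum_Bw_B\,q(B)\ge\gamma .
\]
This completes the proof of Proposition~\ref{pr:many}.\qed

\begin{thebibliography}{CQS26}

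\bibitem[AL12]{AL} D. Aldous and D. Lanoue. A lecture on the averaging process. \emph{Probab. Surv.} 9 (2012), 90--102.

\bibitem[Alo26]{Alon} G. Alon. Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151, 2026.

\bibitem[AKP25]{AKP} G. Alon, G. Kozma and D. Puder. On the Aldous--Caputo spectral gap conjecture for hypergraphs. \emph{Math. Proc. Cambridge Philos. Soc.} (2025). arXiv:2311.02505.

\bibitem[AP26]{AP} G. Alon and D. Puder. Aldous-type spectral gaps in unitary groups. arXiv:2603.00353, 2026.

\bibitem[Ban38]{Banach} S. Banach. \"Uber homogene Polynome in $(L^2)$. \emph{Studia Math.} 7 (1938), 36--44.

\bibitem[BC24]{BC} A. Bristiel and P. Caputo. Entropy inequalities for random walks and permutations. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024), 54--81.

\bibitem[CLR10]{CLR} P. Caputo, T. M. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23 (2010), 831--851.

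\bibitem[CQS26]{CQS} P. Caputo, M. Quattropani and F. Sau. Aldous' spectral gap phenomena in stochastic exchange models. arXiv:2609.10450, 2026.

\bibitem[CR19]{CR} D. Carando and J. T. Rodr\'iguez. Symmetric multilinear forms on Hilbert spaces: where do they attain their norm? \emph{Linear Algebra Appl.} 563 (2019), 178--192.

\bibitem[Ces16]{Cesi} F. Cesi. A few remarks on the octopus inequality and Aldous' spectral gap conjecture. \emph{Comm. Algebra} 44 (2016), 279--302.

\bibitem[DP91]{DP} A. De Masi and E. Presutti. \emph{Mathematical methods for hydrodynamic limits}. Lecture Notes in Mathematics 1501, Springer, 1991.

\bibitem[H+09]{HKW} R. H\"ubener, M. Kleinmann, T.-C. Wei, C. Gonz\'alez-Guill\'en and O. G\"uhne. Geometric measure of entanglement for symmetric states. \emph{Phys. Rev. A} 80 (2009), 032324.

\bibitem[Lig85]{Liggett} T. M. Liggett. \emph{Interacting particle systems}. Springer, 1985.

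\bibitem[PP20]{PP} O. Parzanchevski and D. Puder. Aldous's spectral gap conjecture for normal sets. \emph{Trans. Amer. Math. Soc.} 373 (2020), 7067--7086.

\bibitem[Sag01]{Sagan} B. E. Sagan. \emph{The symmetric group}. Second edition, Springer, 2001.

\end{thebibliography}

\end{document}
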